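\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\calA}{\mathcal A}
\newcommand{\calG}{\mathcal G}
\newcommand{\calO}{\mathcal O}
\newcommand{\Fbar}{\overline{\F}}
\newcommand{\kbar}{\overline{k}}
\newcommand{\Sbar}{\overline{S}}
\newcommand{\Pbar}{\overline{P}}
\newcommand{\Ybar}{\overline{Y}}
\newcommand{\Hhat}{\widehat{\mathrm H}}
\newcommand{\reg}{\mathrm{reg}}
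\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}

\title[Maximal subfields over function fields]{Division algebras over function fields, maximal subfields and maximal tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study which Brauer classes are split by the maximal subfields of a central simple algebra $A$ whose degree is prime to the characteristic. Our base is the function field of a variety of dimension at least two. The ground field is arbitrary, except that for surfaces we exclude proper subfields of $\Fbar_p$. We show that only the multiples of $[A]$ are split by all maximal subfields, and that one well-chosen subfield detects this for all classes on a given model. We deduce the exact genus of every such division algebra, and of the corresponding groups of inner type $\mathsf A$. In particular, quaternion algebras over the function field of a complex, real or $p$-adic variety of dimension at least two are determined by their quadratic subfields.
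\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a central simple algebra of degree $n$ over a field $K$. By a \emph{maximal subfield} of $A$ we mean a subfield of degree $n$ over $K$. An extension of degree $n$ is isomorphic to such a subfield exactly when it splits $A$. How much do these fields remember about $A$? More precisely, how large is the group
\[
\mathcal B(A):=\{\beta\in\Br(K): \beta_L=0 \text{ for every maximal subfield } L\subset A\}?
\]
It contains the cyclic group $\langle[A]\rangle$. By Amitsur's theorem \cite{Amitsur}, the function field of the Severi--Brauer variety of $A$ splits nothing more, but finite splitting fields need not behave like the generic one.

Interest in this question comes from work of Prasad and Rapinchuk on length spectra of locally symmetric spaces \cite[Remark 5.4]{PR}. It led Chernousov, Rapinchuk and Rapinchuk \cite{CRR1} to pose the problem of determining the \emph{genus} $\gen(D)$ of a central division algebra $D$. This is the set of classes of division algebras with the same degree and the same maximal subfields as $D$. Over suitable large fields the genus of a quaternion algebra is nontrivial, by examples of Rost, Wadsworth and Schacher recorded in \cite{GS}, and the genus can even be infinite \cite{Meyer,Tik1}. What happens over the function field of a variety?

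\subsection{Function fields}
Let $X$ be a regular variety of dimension $d$ over a field $k$, with function field $K$. We regard $\Br(X)$ as a subgroup of $\Br(K)$. Our standing hypothesis is the following.
\begin{equation}\tag{$*$}\label{star}
\parbox{0.85\textwidth}{We have $d\geq 2$. If $d=2$ and $k$ is algebraic over a finite field, then $k$ is algebraically closed.}
\end{equation}

\begin{theorem}\label{thm:main}
Assume \eqref{star}, and let $A$ be a central simple $K$-algebra whose degree $n$ is invertible in $k$. Then $A$ has a maximal subfield $L$, whose Galois closure has group $S_n$, such that
\[
\ker\bigl(\Br(X)\to\Br(L)\bigr)\subset\langle[A]\rangle .
\]
In particular, $\mathcal B(A)=\langle[A]\rangle$.
\end{theorem}

The last assertion follows from the first, because any class in $\Br(K)$ belongs to $\Br(X)$ once $X$ is small enough.

\begin{remark}
We impose no finiteness condition on $k$ or on $\Br(X)$. The ground field may be $\C$, $\R$, $\Q_p$ or $\Fbar_p$. It may also be one of the fields of \cite{Meyer,Tik1}, over which the genus is infinite.
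\end{remark}

Earlier results on function fields rest on ramification: algebras with the same maximal subfields ramify at the same discrete valuations. Garibaldi and Saltman \cite{GS} used this to show that quaternion algebras have trivial genus when the unramified Brauer group has no $2$-torsion. Triviality of the genus of quaternion algebras is also known to pass from $k$ to $k(t)$ \cite{RR}; see \cite{KM,CRR1} for related results. In general the method gives an upper bound in terms of the unramified Brauer group. This yields finiteness of the genus over finitely generated fields \cite{CRR1,CRR2} and, for quaternion algebras, over function fields of real varieties \cite{Tik2}. It cannot separate two algebras whose difference is locally trivial.

\begin{example}
Let $X$ be a complex projective K3 surface of Picard rank $\rho$. Each of the $2^{22-\rho}-1$ nonzero classes in $\Br(X)[2]$ is represented by a quaternion algebra over $\C(X)$ \cite{deJong}. All of these split over the completion at every divisorial valuation. By Theorem~\ref{thm:main}, each of them has a quadratic subfield that embeds in none of the others.
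\end{example}

\begin{remark}
The theorem fails for $d=1$. Over a global function field, take two cubic algebras ramified at the same four places, with invariants $\frac13(1,1,-1,-1)$ and $\frac13(1,-1,1,-1)$. They have the same maximal subfields, and their classes are independent. We do not treat surfaces over proper subfields of $\Fbar_p$, nor degrees divisible by the characteristic.
\end{remark}

\subsection{Application: the genus of a division algebra}
Classes that generate the same subgroup of $\Br(K)$ have the same splitting fields. Under \eqref{star}, nothing else contributes to the genus.

\begin{theorem}[see Theorem~\ref{thm:genus}]
Assume \eqref{star}. A central division algebra over $K$ of exponent $e$ invertible in $k$ has genus of cardinality $\varphi(e)$. If $e=2$, the algebra is determined by its maximal subfields.
\end{theorem}

\subsection{Application: maximal tori}
The genus $\gen(G)$ of a simple algebraic $K$-group $G$ is the set of isomorphism classes of inner forms of $G$ that have the same isomorphism classes of maximal $K$-tori as $G$; see \cite{CRR3}.

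\begin{theorem}[see Theorem~\ref{thm:tori}]
Assume \eqref{star}. Let $A$ be a central simple $K$-algebra of exponent $e$ whose degree $n\geq 2$ is invertible in $k$. Then $\gen(\SL_1(A))$ has $\varphi(e)/2$ elements if $e>2$, and one element otherwise.
\end{theorem}

\subsection{Outline of the paper}
The proof of Theorem~\ref{thm:main} occupies \S\S\ref{s:ingredients}--\ref{s:proof}. We reduce to a surface $S$. A maximal subfield is then the function field of a spectral surface $Y$ inside the Severi--Brauer scheme $P\to S$. A Brauer class on $P$ can vanish on $Y$ only if $Y$ carries unexpected line bundles, so we need a Noether--Lefschetz theorem. We compute the monodromy of the spectral surfaces by counting eigenvalues of random matrices over finite fields, using the moment method of Katz \cite{KatzMMP}.

For most ground fields Hilbert irreducibility then gives a good surface, as in Terasoma's work on complete intersections \cite{Terasoma}. Over $\Fbar_p$, parity can force an extra Tate class on every member of the family, cf.~\cite{dJK}. We deal with this by prescribing the position of the corresponding eigenline of Frobenius modulo $\ell$. That technique is due to Frei, Hassett and V\'arilly-Alvarado \cite{FHV}, who use it to make Brauer classes vanish. The applications are proved in \S\S\ref{s:genus}--\ref{s:tori}.

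\subsection*{Notation}
A variety is an integral separated scheme of finite type over a field. A bar denotes base change to an algebraic closure. Cohomology is \'etale, and $\Br(Z)=\HH^2(Z,\G_m)$. If $Y\subset Z$ is closed with open complement $j$, then $\HH^i(Z,Y;-)$ means $\HH^i(Z,j_!-)$. The letter $\ell$ denotes a prime invertible on the schemes at hand, and we fix embeddings $\overline{\Q}_\ell\hookrightarrow\C$. We write $\varphi$ for Euler's function.

\section{Ingredients for the proof}\label{s:ingredients}

\subsection{Brauer groups}
The Brauer group of a regular variety $Z$ injects into that of its function field. Put $\Hhat^2(Z):=\varprojlim_a\HH^2(Z,\mu_{\ell^a})$. The Kummer sequence gives an exact sequence
\begin{equation}\label{eq:kummer}
0\to\varprojlim_a\Pic(Z)/\ell^a\xrightarrow{c_1}\Hhat^2(Z)\to T_\ell\Br(Z)\to 0,
\end{equation}
whose last term is torsion free. A finite flat morphism $\pi$ of degree $n$ induces norm maps $\pi_*$ on the three terms, with $\pi_*\pi^*=n$.

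Let $\calA$ be an Azumaya algebra of degree $n$ on a regular variety $S$, with Severi--Brauer scheme $P$. By \cite[Ch.~II, Theorem 2]{Gabber}, the sequence
\begin{equation}\label{eq:gabber}
0\to\langle[\calA]\rangle\to\Br(S)\to\Br(P)\to0
\end{equation}
is exact. Applying $\mathrm{Hom}(\Q_\ell/\Z_\ell,-)$ shows that $n$ kills the cokernel of $T_\ell\Br(S)\to T_\ell\Br(P)$.

\subsection{A weak Lefschetz theorem}
The following result is due to Deligne; see \cite[\S3]{KatzACT}. We recall the proof because we need finite coefficients.

\begin{lemma}\label{lem:lefschetz}
Let $Z$ be a smooth variety of dimension $r+2$ over an algebraically closed field, and let $f\colon Z\to\PP^M$ be quasi-finite. For a general linear subspace $\Pi$ of codimension $r$, the map
\[
\HH^i(Z,\Z/\ell)\to\HH^i(f^{-1}\Pi,\Z/\ell)
\]
is bijective for $i\leq1$ and injective for $i=2$.
\end{lemma}

\begin{proof}
Let $\mathcal K=Rf_*\Z/\ell$. Since $f$ is quasi-finite, $\mathcal K[r+2]$ lies in perverse degrees $\geq0$ \cite[2.2.5]{BBD}. The complement of $\Pi$ is a union of $r$ affine open sets. Artin vanishing \cite[4.1.2]{BBD} therefore gives $\HH^i_c(\PP^M\smallsetminus\Pi,\mathcal K)=0$ for $i\leq2$. This proves the assertion for $\HH^i(\PP^M,\mathcal K)\to\HH^i(\Pi,\mathcal K)$.

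The universal linear subspace is smooth over $\PP^M$. Smooth base change, followed by generic base change over the Grassmannian \cite[Th\'eor\`eme 1.9]{Finitude}, identifies $\HH^i(\Pi,\mathcal K)$ with $\HH^i(f^{-1}\Pi,\Z/\ell)$ for general $\Pi$.
\end{proof}

\subsection{Moments and monodromy}
Let $U$ be a smooth geometrically connected variety over $\F_q$, and let $\calG$ be a lisse $\Q_\ell$-sheaf on $U$ that is pure of weight $0$. Its geometric monodromy group $G$ is the Zariski closure of the image of $\pi_1(\overline U)$. It acts semisimply on the stalks \cite[3.4.1(iii)]{WeilII}.

\begin{lemma}\label{lem:average}
Suppose that the average of $\Tr(\Frob_u\mid\calG)$ over $u\in U(\F_{q^m})$ converges as $m\to\infty$. Then its limit is the dimension of the space of $G$-invariants in a stalk.
\end{lemma}

\begin{proof}
By the trace formula and \cite[3.3.1]{WeilII}, the average is $\sum_i\lambda_i^m+O(q^{-m/2})$, where the $\lambda_i$ are the eigenvalues of Frobenius on the coinvariants. These have absolute value $1$. Along a suitable sequence $m\to\infty$, all the $\lambda_i^m$ tend to $1$.
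\end{proof}

We also use Larsen's eighth moment conjecture, proved by Guralnick and Tiep, in the following form.

\begin{theorem}[{\cite[Theorem 1.4]{GT}}]\label{thm:GT}
Let $V$ be a complex vector space of dimension at least $8$, with a nondegenerate symmetric or alternating form. Let $G$ be a Zariski closed group of isometries whose identity component $G^\circ$ is reductive. If $\dim(V^{\otimes8})^G=105$, which is the value for the full isometry group, then $G^\circ$ is $\SO(V)$ or $\Sp(V)$, respectively.
\end{theorem}

\subsection{Specialization}\label{ss:special}
Let $U$ be a dense open subset of an affine space over a finitely generated field $k_0$. We need two standard facts.
\begin{itemize}
\item[(H)] Suppose that $k_0$ is infinite, and that finitely many $\ell$-adic representations of $\pi_1(U)$ are given, possibly for different $\ell$. Then there is a point $u\in U(k_0)$ whose decomposition group has the same image as $\pi_1(U)$ in each of them. Indeed, $k_0$ is Hilbertian, and a compact $\ell$-adic Lie group has open Frattini subgroup \cite[\S10.6]{Serre}.
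\item[(C)] Suppose that $k_0$ is finite. In any finite quotient of $\pi_1(U)$, every element in the image of $\pi_1(\overline U)$ is a Frobenius element of a point of $U$ over some finite extension of $k_0$. This is a case of the Chebotarev density theorem.
\end{itemize}

\section{Preliminaries}\label{s:prelims}

In this section $S$ is a smooth, geometrically integral, affine surface over a field $k$. We let $\calA$ be an Azumaya algebra on $S$, free as a module, whose degree $n\geq2$ is invertible in $k$. Its Severi--Brauer scheme is $P\to S$. From now on $\ell$ is a prime divisor of $n$. Let $b$ be the largest of the numbers $\dim\HH^2(\Pbar,\mu_\ell)$, and fix an even integer $\delta$ with
\begin{equation}\label{eq:delta}
\delta-1\geq\max(8,b+1)^2 .
\end{equation}

\subsection{Spectral surfaces}
Put $r=n^2$. Choose a basis of $\calA$ and a closed embedding of $S$ in an affine space. Let $W$ be the affine space of $r$-tuples of polynomials of degree at most $\delta+1$ on that space. A point $w\in W$ defines a section of $\calA$. These sections can take arbitrary values at any $\delta+2$ distinct points of $S$, and can have an arbitrary $1$-jet at any one point.

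Let $\chi_w\in\calO(S)[T]$ be the reduced characteristic polynomial of $w$. The \emph{spectral surface}
\[
\pi\colon Y_w:=\Spec\calO(S)[T]/(\chi_w)\longrightarrow S
\]
is finite and flat of degree $n$. A matrix is \emph{regular} if all its eigenspaces are lines. The scheme of lines stable under an everywhere regular endomorphism is the zero scheme of its characteristic polynomial. Thus an everywhere regular $w$ determines a closed embedding $Y_w\subset P$ over $S$.

\begin{prop}\label{prop:spectral}
For all $w$ in a dense open subset of $W$, the following hold.
\begin{enumerate}
\item The section $w$ is everywhere regular, and $Y_w$ is smooth.
\item We have $\HH^i(\Pbar,\Ybar_w;\mu_{\ell^a})=0$ for $i\leq2$ and all $a$.
\item The polynomial $\chi_w$ is separable, with Galois group $S_n$ over the function field of $\Sbar$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $k$ is algebraically closed. Let $\mathbf A=S\times\mathbb A^r$ be the total space of $\calA$, and $\mathbf A^{\reg}$ its regular locus. Matrices with an eigenspace of dimension $j$ have codimension $j^2-1$. So the complement of $\mathbf A^{\reg}$ has codimension $3$. As the evaluation map $S\times W\to\mathbf A$ is smooth, the graph of a general $w$ avoids this complement.

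The characteristic polynomial is a smooth morphism on regular matrices. For fixed $x\in S$, the $1$-jet of $\chi_w$ at $x$ is therefore a smooth function of $w$, as long as $w(x)$ is regular. For fixed $\lambda\in k$, the surface $Y_w$ is singular at $(x,\lambda)$ exactly when $\chi_w$ and its three partial derivatives vanish there. These are four independent affine linear conditions on the jet. The pair $(x,\lambda)$ has three parameters, so we obtain (1).

Let $\widetilde{\mathbf A}\subset\mathbf A\times_SP$ parametrize an element together with a stable line. It is a vector bundle over $P$, of total dimension $r+2$. Let $Z\subset\widetilde{\mathbf A}$ be the preimage of $\mathbf A^{\reg}$. Over a matrix whose largest eigenspace has dimension $j$, the fiber of $\widetilde{\mathbf A}$ has dimension $j-1$. Hence the complement of $Z$ has codimension at least $\min_{j\geq2}(j^2-j)=2$. By homotopy invariance and purity,
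\[
\HH^i(P,\Z/\ell)=\HH^i(Z,\Z/\ell)\qquad\text{for } i\leq2 .
\]

Embed $\mathbf A$ in a projective space, using the monomials of degree at most $\delta+1$ and the $r$ fiber coordinates. The graphs of the sections $w\in W$ are cut out by the linear subspaces of codimension $r$ in an open cell of the Grassmannian. The map $Z\to\mathbf A$ is quasi-finite, and the preimage of a general graph is $Y_w$. Lemma~\ref{lem:lefschetz} gives (2) for $a=1$, and the general case follows by induction on $a$.

For (3), apply the case $i=0$ of Lemma~\ref{lem:lefschetz} to the variety of elements of $\mathbf A$ with $n$ distinct, ordered eigenvalues. This variety is smooth and irreducible, and it is an $S_n$-torsor over an open subset of $\mathbf A$. Its pullback by a general $w$ is therefore nonempty and connected.
\end{proof}

\subsection{A criterion for injectivity}
Let $w\in W(k)$ satisfy Proposition~\ref{prop:spectral}, and write
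\[
Y=Y_w,\qquad R=\HH^3(\Pbar,\Ybar;\Z_\ell(1)).
\]
The module $R$ is torsion free by Proposition~\ref{prop:spectral}(2), and $R/\ell$ injects into $\HH^3(\Pbar,\Ybar;\mu_\ell)$. The Hochschild--Serre spectral sequence shows that $\HH^2(P,Y;\mu_{\ell^a})=0$ and that $\HH^3(P,Y;\mu_{\ell^a})$ injects into $\HH^3(\Pbar,\Ybar;\mu_{\ell^a})$. We obtain exact sequences
\begin{equation}\label{eq:finite}
0\to\HH^2(P,\mu_{\ell^a})\to\HH^2(Y,\mu_{\ell^a})\to\HH^3(\Pbar,\Ybar;\mu_{\ell^a})
\end{equation}
and, in the limit,
\begin{equation}\label{eq:limit}
0\to\Hhat^2(P)\to\Hhat^2(Y)\xrightarrow{\ \partial\ }R .
\end{equation}
The first two terms are taken over $k$, while the third is geometric. This is why the arithmetic of $k$ will play no role.

\begin{lemma}\label{lem:criterion}
Suppose that there is a $\Z_\ell$-submodule $\Lambda\subset\Hhat^2(Y)$ such that:
\begin{enumerate}
\item $\pi_*\Lambda$ is torsion;
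\item $R/\partial\Lambda$ is torsion free;
\item $\partial c_1(M)\in\Q_\ell\cdot\partial\Lambda$ for every line bundle $M$ on $Y$.
\end{enumerate}
Then $\Br(P)[\ell]\to\Br(Y)$ is injective.
\end{lemma}

\begin{proof}
Lift a class in the kernel to $\eta\in\HH^2(P,\mu_\ell)$. Then $\eta|_Y$ is the reduction of $c_1(M)$ for some line bundle $M$. By \eqref{eq:finite}, we have $\partial c_1(M)\in\ell R$. Conditions (2) and (3) give $v\in\Lambda$ with $\partial c_1(M)=\ell\,\partial v$. By \eqref{eq:limit}, there is a class $x\in\Hhat^2(P)$ with
\[
x|_Y=c_1(M)-\ell v .
\]
It reduces to $\eta$ modulo $\ell$, by the injectivity in \eqref{eq:finite}.

Let $x'$ be the image of $x$ in $T_\ell\Br(P)$. Tate modules are torsion free, so (1) gives $\pi_*(x'|_Y)=0$. By \eqref{eq:gabber}, the class $nx'$ is the pullback of some $y\in T_\ell\Br(S)$. Then
\[
ny=\pi_*\pi^*y=n\,\pi_*(x'|_Y)=0 .
\]
Hence $y=0$ and $x'=0$. By \eqref{eq:kummer}, the class $\eta$ comes from $\Pic(P)$, so its image in $\Br(P)$ is zero.
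\end{proof}

\subsection{Monodromy of the spectral surfaces}\label{ss:monodromy}
For a smooth surface $Y$, let $\HH^\flat(Y)\subset\HH^2(\Ybar,\Q_\ell(1))$ be the image of the cohomology of a smooth compactification of $\Ybar$. It does not depend on the compactification, and it contains the classes of all line bundles. Over a finite field it is the part of weight $0$, and the remaining weights are positive.

Choose a finitely generated subfield $k_0\subset k$ over which our data are defined. If $k$ is not algebraic over a finite field, take $k_0$ infinite. Spread the data out over a regular integral scheme $B$ of finite type over $\Z[1/n]$ with function field $k_0$. We may assume that $S\to B$ is smooth with geometrically integral fibers.

There is a dense open subset $U\subset W_B$ with the following properties.
\begin{itemize}
\item Proposition~\ref{prop:spectral} holds on the generic fiber $U_{k_0}$, and part (1) holds on all of $U$.
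\item The $\ell$-adic cohomology groups of $\Sbar$, $\Pbar$, $\Ybar_w$ and $(\Pbar,\Ybar_w)$ are the stalks of lisse sheaves on $U$.
\item The subspaces $\HH^\flat(S)$ and $\HH^\flat(Y_w)$ form lisse subsheaves.
\end{itemize}
The second property follows from generic base change. For the third, the subspaces at the generic point are canonical, hence Galois stable, and so define lisse subsheaves. Smooth compactifications of the geometric generic fibers spread out over a finite cover of a dense open subset. This identifies the stalks over that subset.

Let $\xi$ be the first Chern class of the relative canonical bundle of $P\to S$. It is nonzero on the fibers. By Proposition~\ref{prop:spectral}(2), we have a lisse subsheaf
\[
C:=\HH^\flat(S)\oplus\Q_\ell\,\xi\ \subset\ \HH^\flat(Y_w),
\]
and it is contained in the image of $\HH^2(\Pbar,\Q_\ell(1))$.

Fix a closed point of $B$, with residue field $\F_q$, over which the fiber $U_0$ of $U$ is nonempty. If $k_0$ is finite, then $U_0=U$.

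\begin{prop}\label{prop:monodromy}
There is a decomposition $\HH^\flat(Y_w)=C\oplus V$ of representations of $\pi_1(U_0)$, with $\dim V\geq\max(8,b+1)$. The identity component of the geometric monodromy group of $V$ is $\SO(V)$ or $\Sp(V)$, for a nondegenerate form defined over $\Q_\ell$.
\end{prop}

\begin{proof}
We first compute the moments of the number of points on a random spectral surface. We then read them as dimensions of invariants, and apply Theorem~\ref{thm:GT}.

Let $\F$ be an extension of $\F_q$ with $Q$ elements; all limits are for $Q\to\infty$. For a matrix $a\in\mathrm M_n(\F)$, let $\nu(a)$ be the number of its distinct eigenvalues in $\F$. For uniformly distributed $a$,
\begin{equation}\label{eq:mean}
\EE(\nu)=Q\Bigl(1-\prod_{i=1}^n(1-Q^{-i})\Bigr)=1+Q^{-1}+O(Q^{-2}).
\end{equation}
The number of regular matrices with characteristic polynomial $\chi$ is
\[
\frac{|\GL_n(\F)|}{|(\F[T]/\chi)^\times|}=Q^{n^2-n}\bigl(1+O(Q^{-1})\bigr),
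\]
uniformly in $\chi$. So the characteristic polynomial is asymptotically uniform among monic polynomials of degree $n$. Such a polynomial vanishes at two given points with probability $Q^{-2}$. Hence $\EE(\nu(\nu-1))\to1$, and the variance of $\nu$ tends to $1$.

Now let $w$ be uniformly distributed in $W(\F)$, and set
\[
\tau(w)=\frac1Q\sum_{x\in S(\F)}\bigl(\nu(w(x))-1\bigr).
\]
This makes sense because each fiber $\calA(x)$ is a matrix algebra. There are $Q^2(1+o(1))$ summands. They are bounded and identically distributed, and any $\delta+2$ of them are independent. By \eqref{eq:mean}, we have $\EE(\tau)\to1$.

Expand the $j$-th moment of $\tau-\EE(\tau)$, for $j\leq\delta+2$. Terms in which some point $x$ occurs just once have expectation zero. Among the other terms, those in which some point occurs at least three times contribute $O(Q^{-1})$ in total. Only the pairings remain. So, if $\mathbf z$ is a standard Gaussian variable,
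\begin{equation}\label{eq:moments}
\EE(\tau^j)\longrightarrow\EE\bigl((1+\mathbf z)^j\bigr)\qquad(j\leq\delta+2).
\end{equation}
The complement of $U_0(\F)$ has probability $O(Q^{-1})$, and $\EE(\tau^{\delta+2})$ is bounded. By H\"older's inequality, \eqref{eq:moments} remains true for $j\leq\delta$ if we average over $U_0(\F)$ only.

For $w\in U_0(\F)$ we have $Q\,\tau(w)=|Y_w(\F)|-|S(\F)|$. The smooth affine surfaces $\Ybar_w$ and $\Sbar$ have the same $\HH^0$ and $\HH^1$, by Proposition~\ref{prop:spectral}(2) and the choice of $U$. Put $E=\HH^\flat(Y_w)/\HH^\flat(S)$, which is pure of weight $0$. The trace formula and Poincar\'e duality give, uniformly in $w$,
\[
\tau(w)=\Tr(\Frob_w\mid E^\vee)+O(Q^{-1/2}).
\]
Let $G$ be the geometric monodromy group of $E$. Apply Lemma~\ref{lem:average} to the tensor powers of $E^\vee$. Since $\tau$ is real, we may also apply it to $E\otimes E^\vee$. We find
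\[
\dim(E^{\otimes j})^G=\EE\bigl((1+\mathbf z)^j\bigr)\quad(j\leq\delta),\qquad\dim\End_G(E)=2 .
\]
Thus $E=\Q_\ell\oplus V$ as a representation of $G$, with $V$ nontrivial and absolutely irreducible. By the binomial theorem and induction, $\dim(V^{\otimes j})^G=\EE(\mathbf z^j)$ for $j\leq\delta$.

The case $j=2$ provides an invariant nondegenerate form on $V$, which is symmetric or alternating. On a maximal compact subgroup of $G(\C)$, the character of $V$ is real and bounded by $\dim V$. Therefore
\[
(\dim V)^2\geq\frac{\EE(\mathbf z^{\delta})}{\EE(\mathbf z^{\delta-2})}=\delta-1 .
\]
With \eqref{eq:delta}, this gives the bound on $\dim V$. Since $\EE(\mathbf z^8)=105$, Theorem~\ref{thm:GT} identifies $G^\circ$.

Finally, $\HH^\flat(Y_w)$ is pure, hence semisimple under $\pi_1(\overline U_0)$. Its invariants contain $C$, and so equal $C$ by a count of dimensions. The only other isotypic component is a copy of $V$. Both components are stable under $\pi_1(U_0)$, in which $\pi_1(\overline U_0)$ is normal.
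\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{s:proof}

We keep the notation of \S\ref{s:prelims}. The main task is to find one spectral surface to which Lemma~\ref{lem:criterion} applies for every $\ell$ dividing $n$. We begin with the fields over which extra line bundles can be avoided altogether.

\begin{prop}\label{prop:hilbertian}
If $k$ is not algebraic over a finite field, there is a point $w\in U(k)$ such that $\Br(P)[n]\to\Br(Y_w)$ is injective.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:monodromy}, a vector of $\HH^\flat(Y_w)$ that is fixed by an open subgroup of $\pi_1(U)$ lies in $C$. Since $U$ is normal, $\pi_1(U_{k_0})\to\pi_1(U)$ is surjective. By \S\ref{ss:special}(H), there is a point $w\in U(k_0)$ such that, for every $\ell\mid n$, each vector of $\HH^\flat(Y_w)$ with finite orbit under the absolute Galois group of $k_0$ lies in $C$.

Now regard $Y_w$ as a surface over $k$, and let $M$ be a line bundle on it. The N\'eron--Severi group of a smooth compactification does not change when we pass from $\kbar_0$ to $\kbar$. So the class of $M$ in $\HH^\flat(Y_w)$ is also the class of a line bundle defined over a finite extension of $k_0$. It therefore lies in $C$. It follows that $\partial c_1(M)$ is torsion in $R$, hence zero. Apply Lemma~\ref{lem:criterion} with $\Lambda=0$.
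\end{proof}

Over $\Fbar_p$ this argument breaks down when $V$ is orthogonal of odd dimension, since every element of $\SO(V)$ then fixes a line. We arrange for this line to be spanned by an integral class $v$ with $\partial v\notin\ell R$. We will not need to know whether $v$ is algebraic.

\begin{prop}\label{prop:finite}
If $k=\Fbar_p$, there is a point $w\in U(k)$ such that $\Br(P)[n]\to\Br(Y_w)$ is injective.
\end{prop}

\begin{proof}
Fix a base point in $U(k)$, with spectral surface $Y$. For the moment fix $\ell$ as well. Let $H$ be the preimage of $V$ in $\Hhat^2(Y)=\HH^2(Y,\Z_\ell(1))$. The map $\pi_*$ is equivariant for geometric monodromy, which acts trivially on its target. So it kills $V$, and $\pi_*H$ is torsion.

The quotient $\Hhat^2(Y)/H$ is torsion free, so $H/\ell$ injects into $\HH^2(Y,\mu_\ell)$. By \eqref{eq:finite}, the kernel of $\partial\colon H/\ell\to R/\ell$ has dimension at most $b$. Since $\dim V>b$, there is a class $v_0\in H$ with $\partial v_0\notin\ell R$. Every element of $v_0+\ell H$ has the same property. If the form on $V$ is symmetric, we may therefore assume that $v_0$ is not isotropic.

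Let $\Gamma$ be the image of $\pi_1(\overline U)$ in $\prod_{\ell\mid n}\GL(V_\ell)$, where we now display the dependence on $\ell$. Let $G_\ell^\circ$ be the group $\SO(V_\ell)$ or $\Sp(V_\ell)$ of Proposition~\ref{prop:monodromy}. The Lie algebra of the projection of $\Gamma$ to $\GL(V_\ell)$ is a nonzero ideal in the simple Lie algebra of $G_\ell^\circ$. So this projection contains an open subgroup of $G_\ell^\circ(\Q_\ell)$. A closed subgroup of a product of pro-$\ell$ groups, for distinct primes $\ell$, is the product of its projections. Hence $\Gamma$ contains a product $\prod_\ell\Gamma_\ell$ of open subgroups $\Gamma_\ell\subset G_\ell^\circ(\Q_\ell)$.

Choose $\gamma_\ell\in\Gamma_\ell$ as follows.
\begin{itemize}
\item If $\dim V_\ell$ is even, no eigenvalue of $\gamma_\ell$ is a root of unity.
\item If $\dim V_\ell$ is odd, $\gamma_\ell$ fixes the image of $v_0$ in $V_\ell$, and no eigenvalue of $\gamma_\ell$ on $v_0^\perp$ is a root of unity.
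\end{itemize}
This is possible because only finitely many roots of unity have bounded degree over $\Q_\ell$. The condition on eigenvalues thus defines a Zariski open subset of $G_\ell^\circ$, respectively of $\SO(v_0^\perp)$. It is nonempty because the space concerned has even dimension. It therefore meets every open subgroup of the group of $\Q_\ell$-points.

Let $g\in\GL(V_\ell)$ be close enough to $\gamma_\ell$. In the even case, no eigenvalue of $g$ is a root of unity. In the odd case, Hensel's lemma shows that $g$ has a simple eigenvalue near $1$, whose eigenline is spanned by the image of some $v\in v_0+\ell H$. No other eigenvalue of $g$ is a root of unity. Put $\Lambda=0$ in the even case and $\Lambda=\Z_\ell v$ in the odd case. In both cases $\Lambda$ satisfies conditions (1) and (2) of Lemma~\ref{lem:criterion}, and every vector of $V_\ell$ fixed by a positive power of $g$ lies in $\Q_\ell\Lambda$.

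By \S\ref{ss:special}(C), there is a point $w$ of $U$ over a finite field with a Frobenius element that is this close to $\gamma_\ell$ for all $\ell\mid n$ at once. The path that defines this Frobenius element identifies the cohomology of $Y$ with that of $Y_w$ over $k$. The identification respects $\partial$, $\pi_*$ and the decomposition $C\oplus V$.

Any line bundle $M$ on $Y_w$ is defined over a finite field. The component of $c_1(M)$ in $V_\ell$ is thus fixed by a positive power of Frobenius, and so lies in $\Q_\ell\Lambda$. Since $\partial$ kills $C$, condition (3) of Lemma~\ref{lem:criterion} holds as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $n\geq2$. Choose $t_1,\dots,t_{d-2}\in K$ algebraically independent over $k$. Let $k_1$ be the perfect closure of $k(t_1,\dots,t_{d-2})$, put $K'=Kk_1$, and let $k'$ be the algebraic closure of $k_1$ in $K'$. Then $K'/K$ is purely inseparable, and $K'$ is the function field of a smooth, geometrically integral, affine surface $S$ over $k'$. By \eqref{star}, either $k'$ is not algebraic over a finite field, or $k'=\Fbar_p$.

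Shrink $S$ so that the inclusion $K\subset K'$ is induced by a morphism $S\to X$, and so that $A\otimes K'$ extends to an Azumaya algebra $\calA$ that is free as a module. Choose $w$ by Proposition~\ref{prop:hilbertian} or \ref{prop:finite}, applied over $k'$. By Proposition~\ref{prop:spectral}, the surface $Y_w$ is smooth and integral. Its function field $L'=K'[w]$ is a maximal subfield of $A\otimes K'$, whose Galois closure has group $S_n$.

Purely inseparable extensions do not change absolute Galois groups. So $L'=L\otimes_KK'$ for a separable extension $L/K$ of degree $n$, whose Galois closure also has group $S_n$. For the same reason, and because $n$ is invertible,
\[
\Br(K)[n]=\Br(K')[n],\qquad\Br(L)[n]=\Br(L')[n].
\]
In particular $L$ splits $A$, so it embeds in $A$ as a maximal subfield.

Let $\beta\in\Br(X)$ be split by $L$. Then $n\beta=0$. The pullback of $\beta$ to $Y_w$ vanishes, since it vanishes at the generic point. By the choice of $w$, the pullback to $P$ vanishes too. By \eqref{eq:gabber}, the pullback to $S$ is a multiple of $[\calA]$. Therefore $\beta$ is a multiple of $[A]$ in $\Br(K)[n]=\Br(K')[n]$.
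\end{proof}

\section{Application: the genus of a division algebra}\label{s:genus}

Let $D$ be a central division algebra of degree $n$ over $K$. Recall that $\gen(D)\subset\Br(K)$ consists of the classes of central division algebras $D'$ of degree $n$ such that an extension of degree $n$ embeds in $D'$ exactly when it embeds in $D$.

\begin{theorem}\label{thm:genus}
Assume \eqref{star}, and let $D$ be a central division algebra over $K$ whose exponent $e$ is invertible in $k$. Then
\[
\gen(D)=\{\,j[D]: j\in(\Z/e\Z)^\times\}.
\]
In particular, if $\operatorname{char}k\neq2$, two quaternion division algebras over $K$ with the same quadratic subfields are isomorphic.
\end{theorem}

\begin{proof}
The degree and the exponent of $D$ have the same prime divisors, so Theorem~\ref{thm:main} applies to $D$ and to every algebra in its genus. If $[D']\in\gen(D)$, it gives $[D']\in\langle[D]\rangle$ and $[D]\in\langle[D']\rangle$. Conversely, a generator of $\langle[D]\rangle$ has the same splitting fields as $D$. It therefore has the same index, and the division algebra that represents it has the same maximal subfields.
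\end{proof}

\section{Application: groups with the same maximal tori}\label{s:tori}

Let $A$ be a central simple $K$-algebra of degree $n\geq2$. We recall the following standard facts.
\begin{itemize}
\item The inner forms of $\SL_1(A)$ are the groups $\SL_1(A')$, with $A'$ central simple of degree $n$.
\item We have $\SL_1(A)\simeq\SL_1(A')$ exactly when $[A']=\pm[A]$.
\item The maximal tori of $\SL_1(A)$ are the norm one tori $T_L$ of the \'etale subalgebras $L\subset A$ of dimension $n$.
\item An \'etale algebra of dimension $n$ embeds in $A$ exactly when each of its field factors splits $A$.
\end{itemize}

\begin{theorem}\label{thm:tori}
Assume \eqref{star}, and suppose that $n$ is invertible in $k$. Let $A$ and $A'$ be central simple $K$-algebras of degree $n$. Then $\SL_1(A)$ and $\SL_1(A')$ have the same isomorphism classes of maximal tori if and only if $\langle[A]\rangle=\langle[A']\rangle$. Consequently, if $A$ has exponent $e$, then $\gen(\SL_1(A))$ is in bijection with $(\Z/e\Z)^\times/\{\pm1\}$.
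\end{theorem}

\begin{proof}
If the two classes generate the same subgroup, the algebras have the same splitting fields. They then have the same \'etale subalgebras of dimension $n$, so the groups have the same maximal tori.

Conversely, suppose that the maximal tori agree. Shrink $X$ so that $[A']\in\Br(X)$, and choose $L\subset A$ as in Theorem~\ref{thm:main}. Then $T_L\simeq T_{L'}$ for some \'etale subalgebra $L'\subset A'$ of dimension $n$. The rational permutation representation attached to $L$ is the sum of the trivial representation and the rational character module of $T_L$. So the permutation representations attached to $L$ and $L'$ are isomorphic.

The two homomorphisms from the absolute Galois group of $K$ to $S_n$ thus have the same kernel, and the first is surjective. They differ by an automorphism of $S_n$ that preserves numbers of fixed points. Such an automorphism preserves transpositions, so it is inner. Hence $L'\simeq L$, and $L$ splits $A'$. By the choice of $L$, we get $[A']\in\langle[A]\rangle$. The opposite inclusion follows by symmetry.
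\end{proof}

\end{document}
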